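\documentclass{amsart}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}

\title[Connectivity decay below the uniqueness threshold]{Connectivity decay below the uniqueness threshold:\\ Products and symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
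\begin{abstract}
Let $\G$ be a direct product of two infinite finitely generated groups and consider Bernoulli bond percolation on any Cayley graph of $\G$.
We prove that for every $p<p_u$ the two-point function decays exponentially and lies in $\ell^4(\G)$.
The exponent $4$ is optimal, and the $L^2$ boundedness threshold can be strictly smaller than $p_u$.
For $\Sp_{2g}(\Z)$, $g\geq2$, we obtain exponential decay and summability with exponent $8$.
\end{abstract}
\maketitle

\section{Introduction}
For Bernoulli bond percolation on $\Z^d$ the probability $\tau_p(x)$ that the origin is connected to $x$ obeys a classical dichotomy.
Away from the critical probability $p_c$ there is $c=c(p)>0$ such that for all $x$
\[
\tau_p(x)\leq e^{-c|x|}\quad\text{if }p<p_c,\qquad\qquad \tau_p(x)\geq c\quad\text{if }p>p_c.
\]
The first half was proved by Menshikov \cite{Men86} and by Aizenman and Barsky \cite{AB87}.
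The second half follows from the uniqueness of the infinite cluster.

We study this dichotomy on non-amenable groups.
Let $\G$ be an infinite group with a finite symmetric generating set $S$ and word length $|\cdot|$ (see Section~\ref{sec:setting}).
Percolation on the Cayley graph has a second critical value, the threshold $p_u$ above which the infinite cluster is unique.
By a theorem of Lyons and Schramm \cite{LS99} it is at $p_u$ that $\inf_x\tau_p(x)$ becomes positive.
Schonmann \cite{Sch01} introduced the threshold
\[
p_{\exp}\coloneqq\sup\{p\mid \tau_p(x)\text{ decays exponentially in }|x|\}\leq p_u,
\]
so the dichotomy persists exactly if $p_{\exp}=p_u$.
This equality holds for trees and for one-ended non-amenable planar transitive graphs \cite{Sch02}.
It fails for $\Z^2*\Z/2\Z$ (see \cite[Section~2]{Hut20}).
The problem is to decide for which groups it is true.

The main general tool is the threshold $p_{2\to2}$ up to which the matrix $(\tau_p(x\inv y))_{x,y}$ is bounded on $\ell^2(\G)$.
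Hutchcroft \cite[Section~2]{Hut20} proved $p_{2\to2}\leq p_{\exp}$, and the recent preprint \cite{Ope26} establishes $p_c<p_{2\to2}$ for all non-amenable quasi-transitive graphs.
This gives exponential decay in an initial part of the non-uniqueness phase $(p_c,p_u)$.

Much less is known near $p_u$, even for direct products, which have been basic examples since the work of Grimmett and Newman \cite{GN90}.
For the product of a regular tree $T$ and $\Z$, Schonmann \cite{Sch99} bounded $\tau_{p_u}$ along the factor $T$.
Hutchcroft and Pan \cite{HP24b} proved $p_{2\to2}=p_u$, and hence $p_{\exp}=p_u$, for the product of $T$ with an infinite amenable Cayley graph and for the lamplighter graph over $T$.
Their proof uses the radial symmetry of $T$ and does not apply to arbitrary Cayley graphs of these groups.
They consider it plausible that $p_{2\to2}=p_u$ for many of the graphs known to have non-uniqueness at $p_u$.
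These graphs include non-amenable products \cite{Per00} and Cayley graphs of Kazhdan groups \cite{LS99}.

In this article we prove $p_{\exp}=p_u$ for all products of two infinite groups and all generating sets.
In addition, we show that $\tau_p$ is summable with an exponent that depends neither on the group nor on the generators.

\begin{theorem*}[Theorem~\ref{thm:product}]
Let $\G=\G_1\times\G_2$ with $\G_1,\G_2$ infinite and finitely generated.
On every Cayley graph of $\G$ and for every $p<p_u$ the function $\tau_p$ decays exponentially and
\[
\sum_{x\in\G}\tau_p(x)^4<\infty .
\]
\end{theorem*}

If $p_{2\to2}$ were equal to $p_u$, then $4$ could be replaced by $2$.
However, no improvement is possible, already for the square of the free group $F_2$.

\begin{theorem*}[Theorem~\ref{thm:optimal}]
For every $s<4$ there are a Cayley graph of $F_2\times F_2$ and $p<p_u$ with $\sum_x\tau_p(x)^s=\infty$.
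In particular, $F_2\times F_2$ has Cayley graphs with $p_{2\to2}<p_u$.
\end{theorem*}

The method also applies to some lattices in simple Lie groups of higher rank.

\begin{theorem*}[Theorem~\ref{thm:arithmetic}]
Let $n\geq4$ be even.
Let $\G=\Sp_n(\Z)$ with any generating set, or $\G=\SL_n(\Z)$ with a generating set that is closed under transposition, such as the elementary matrices.
For every $p<p_u$ the function $\tau_p$ decays exponentially and lies in $\ell^8(\G)$.
\end{theorem*}

As a consequence, $p_u$ is controlled by the exponential growth rate $\gr$ of the Cayley graph alone.

\begin{corollary*}[Corollary~\ref{cor:growth}]
We have $p_u\leq\gr^{-1/4}$ for products and $p_u\leq\gr^{-1/8}$ for the above Cayley graphs of $\Sp_n(\Z)$ and $\SL_n(\Z)$.
\end{corollary*}

The proof for products first treats one factor.
If two independent clusters have infinitely many common points in $\G_1$, then clusters started at different points of $\G_2$ come close to each other infinitely often, and they merge when $p$ is increased.
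This birthday effect, which also underlies the estimates of \cite{Sch99,HP24b}, leads to $\tau_p\in\ell^2(\G_1)$.
The conjugation $x\mapsto xax\inv$ with $a\in\G_1$ maps the whole group into $\G_1$.
It uses $x$ twice and therefore doubles the exponent.

Both steps only show that certain intersections of independent clusters are finite.
The main technical result, Proposition~\ref{prop:sharp}, turns this into summability.
It is a sharpness theorem for the intersection of any number of independent clusters with a given set.
For one cluster and a subgroup a stronger statement is proved in \cite{HP24a}.
We use the ghost field of \cite{AB87}, and for the exponential decay we use the decomposition along pivotal edges from \cite{Men86}.

We do not know whether the exponent $8$ is optimal.
The commutation relation behind it requires $n$ to be even, so $\SL_3(\Z)$ is not covered.

\subsection*{Outline of the article}
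Section~\ref{sec:prelim} fixes the notation and provides the tools on disjoint occurrence, pivotal edges, and sprinkling.
Section~\ref{sec:general} deals with arbitrary Cayley graphs.
There we prove the sharpness theorem (Proposition~\ref{prop:sharp}), apply it to centralizers and conjugacy classes (Propositions~\ref{prop:centralizer} and~\ref{prop:doubling}), and pass from decay to exponential decay (Proposition~\ref{prop:exp}).
In Section~\ref{sec:main} we treat products and the two families of matrix groups.
We end by comparing $p_u$ with the growth rate and showing that the exponent $4$ is optimal (Section~\ref{sec:growth}).

\section{Preliminaries}\label{sec:prelim}
\subsection{Setting}\label{sec:setting}
Let $\G$ be an infinite group with identity $1$ and let $S\not\ni1$ be a finite symmetric generating set.
The Cayley graph $G$ has the edges $\{x,xs\}$, $s\in S$, so $\G$ acts on it by left multiplication.
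We write $d(x,y)=|x\inv y|$ for the graph distance and $Z(A)$ for the centralizer of an element or a subset $A$.
A function $f\geq0$ \emph{vanishes at infinity} on $A\subseteq\G$ if $\{x\in A\mid f(x)\geq c\}$ is finite for every $c>0$.

All percolation parameters lie in $(0,1)$.
Under $\PP_p$ the edges are open independently with probability $p$.
We write $x\lr y$ if $x$ and $y$ are joined by an open path, $K(x)$ for the cluster of $x$, and
\[
\tau_p(x,y)\coloneqq\PP_p(x\lr y),\qquad \tau_p(x)\coloneqq\tau_p(1,x)=\tau_p(x\inv).
\]
We also use $\PP_p$ for independent copies $\omega^1,\omega^2,\ldots$ of the percolation.
Their clusters are $K^i(x)$, and $K^i\coloneqq K^i(1)$.
For Harris' inequality and Russo's formula see \cite[Ch.~2]{Gri99}, and for the mass transport principle see \cite[Ch.~8]{LP16}.
Harris' inequality gives
\begin{equation}\label{eq:harris}
\tau_p(xy)\geq\tau_p(x)\tau_p(y).
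\end{equation}
By \cite[Thm.~4.1]{LS99} and Harris' inequality there is almost surely a unique infinite cluster if and only if $\inf_x\tau_p(x)>0$.
Hence, with $\inf\emptyset=1$,
\begin{equation}\label{eq:pu}
p_u=\inf\{p\mid \textstyle\inf_x\tau_p(x)>0\}.
\end{equation}

Let $\theta$ be an automorphism of $\G$ with $\theta(S)=S$.
It is an automorphism of $G$, so $\tau_p\circ\theta=\tau_p$.
We let $\G$ act on itself by twisted conjugation
\[
x*a\coloneqq xa\,\theta(x)\inv
\]
and denote the stabilizer of $a$ by $\G_a$.
For $\theta=\mathrm{id}$ this is ordinary conjugation and $\G_a=Z(a)$.
A non-trivial $\theta$ is needed only for $\SL_n(\Z)$.

\subsection{Disjoint occurrence}
Let $I$ be a finite set and $\omega$ a random subset that contains each $i\in I$ independently with some probability $p_i$.
For increasing events $A,B$ let $A\circ B$ be the event that $\omega$ contains disjoint sets $U\in A$ and $V\in B$.
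The splitting argument of van den Berg and Kesten \cite{BK85} gives the following variant of their inequality.

\begin{lemma}\label{la:bk}
If $A,B$ are increasing and $Q$ is decreasing, then $\PP((A\circ B)\cap Q)\leq\PP(A\cap Q)\PP(B)$.
\end{lemma}
\begin{proof}
Let $\omega'$ be an independent copy of $\omega$.
For $J\subseteq I$ call $(U,V)\in A\times B$ a $J$-pair if
\[
U\subseteq\omega,\qquad V\setminus J\subseteq\omega,\qquad V\cap J\subseteq\omega',\qquad U\cap V\subseteq J.
\]
Let $E_J$ be the event that $\omega\in Q$ and a $J$-pair exists.
The two sides of the claim are $\PP(E_\emptyset)$ and $\PP(E_I)$.
So it suffices to show $\PP(E_J)\leq\PP(E_{J'})$ for $J'=J\cup\{i\}$, $i\notin J$.

Condition on all coordinates of $\omega$ and $\omega'$ other than $i$.
Let $q_1$ and $q_0$ be the indicators of $\omega\in Q$ for $i\in\omega$ and $i\notin\omega$, so that $q_1\leq q_0$.
Consider the $J$-pairs that exist if $i\in\omega$.
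If there is none, $E_J$ does not occur.
If one of them has $i\notin U\cup V$, then $E_J$ and $E_{J'}$ both reduce to $\omega\in Q$.
Otherwise $E_J$ has conditional probability $p_iq_1$, and we pick one such pair $(U,V)$.
If $i\in U\setminus V$, it is a $J'$-pair whenever $i\in\omega$, so $E_{J'}$ has conditional probability at least $p_iq_1$.
If $i\in V\setminus U$, it is a $J'$-pair whenever $i\in\omega'$, so $E_{J'}$ has conditional probability at least $p_i(p_iq_1+(1-p_i)q_0)\geq p_iq_1$.
\end{proof}

\subsection{Pivotal edges and stems}
Consider a configuration on a finite graph $G'$ in which $y\lr x$.
An edge is \emph{pivotal} for $y\lr x$ if it lies on every open path from $y$ to $x$.
All self-avoiding open paths from $y$ to $x$ traverse the pivotal edges $e_1,\ldots,e_N$ in the same order and direction.
Let $C_n$ be the cluster of $y$ after $e_n$ has been closed.
Then $C_1\subseteq\dots\subseteq C_N\not\ni x$, and $e_n$ is the only open edge leaving $C_n$.

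The $n$-th \emph{stem} $s$ of $y\lr x$ consists of the set $C(s)=C_n$ and the states of all edges meeting it.
Its \emph{tip} $u(s)$ is the endpoint of $e_n$ outside $C_n$.
Its \emph{pivotal edges} are $e_1,\ldots,e_n$.
These are the edges that are pivotal for $y\lr u(s)$, so they are determined by $s$.
The $0$-th stem has $C(s)=\emptyset$ and $u(s)=y$.
We write $[s]$ for the event that the edges meeting $C(s)$ have the states prescribed by $s$.
It is independent of the configuration on the graph $G'-C(s)$ obtained by deleting $C(s)$.

\begin{lemma}\label{la:stem}
\begin{enumerate}
\item Let $s$ be a stem starting at $y$. Suppose that $[s]$ occurs and $u(s)\lr x$ in $G'-C(s)$.
Then the pivotal edges for $y\lr x$ are those of $s$, followed by the pivotal edges for $u(s)\lr x$ in $G'-C(s)$.
In particular, $s$ is a stem of $y\lr x$.
\item Suppose that $u\lr x$, $u\lr x'$, and no edge is pivotal for both connections, where $x=x'$ is allowed.
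Then there are edge-disjoint open paths from $u$ to $x$ and from $u$ to $x'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we may assume $C(s)\neq\emptyset$.
A self-avoiding open path from $y$ to $x$ leaves $C(s)$ through the only open edge available and cannot return.
So these paths are exactly the concatenations of such a path from $y$ to $u(s)$ with one from $u(s)$ to $x$ in $G'-C(s)$.
For (2) join a new vertex to $x$ and to $x'$ by two new open edges.
No single edge separates it from $u$, and Menger's theorem applies.
\end{proof}

\subsection{Sprinkling}
For $p<p'$ put $\eps=(p'-p)/(1-p)$.
Percolation with parameter $p'$ arises from percolation with parameter $p$ by \emph{sprinkling}, i.e.\ by additionally opening each edge independently with probability $\eps$.
Fix $a\in\G$ and a geodesic from $1$ to $a$.
Its translate by $w$ joins $w$ to $wa$ and shares an edge with at most $2|a|^2$ other translates.
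Hence, given infinitely many $w$, almost surely one of these translates is completely sprinkled.
Moreover, there is $n_a=n_a(\eps)$ such that this has probability at least $1/2$ for any $n_a$ distinct elements $w$.

The first lemma is a quantitative form of the propagation of long-range order from $s$-normal subgroups in \cite{HP24a}.

\begin{lemma}\label{la:order}
Let $p<p'$, $c>0$, and $g\in\G$.
If $\tau_p(h)\geq c$ and $\tau_p(g\inv hg)\geq c$ for infinitely many $h\in\G$, then $\tau_{p'}(g)\geq c^2$.
In particular, if $p<p_u$ and $A\subseteq\G$ is infinite and invariant under conjugation, then $\inf_A\tau_p=0$.
\end{lemma}
\begin{proof}
For each such $h$ the event $\{1\lr h,\ g\lr hg\}$ has probability at least $c^2$.
By Fatou's lemma, infinitely many of these events occur with probability at least $c^2$.
In that case sprinkling almost surely joins some $h\in K(1)$ to $hg\in K(g)$.
If $\inf_A\tau_p>0$, the first statement applies to all $g$ with the same $c$, and \eqref{eq:pu} gives $p'\geq p_u$ for all $p'>p$.
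\end{proof}

The second lemma bounds intersections of independent clusters by the two-point function.

\begin{lemma}\label{la:touch}
Let $p<p'$ and $a\in\G$. For all $x,y,z\in\G$ we have
\begin{align}
\PP_p(K^1(y)\cap K^2(z)\neq\emptyset)&\leq\eps\inv\tau_{p'}(y,z),\label{eq:meet}\\
\PP_p(x\G_a\cap K^1\cap K^2\neq\emptyset)&\leq(\eps\inv+\eps^{-|a|})\,\tau_{p'}(x*a),\label{eq:once}\\
\PP_p(\#(x\G_a\cap K^1\cap K^2)\geq n_a)&\leq3\eps\inv\tau_{p'}(x*a).\label{eq:often}
\end{align}
\end{lemma}
\begin{proof}
Let $\omega$ agree with $\omega^1$ on the edges meeting $K^1(y)$ and with $\omega^2$ on all other edges.
Then $\omega$ has law $\PP_p$.
Indeed, explore $K^1(y)$ edge by edge in breadth-first order.
Using $\omega^1$ on the first $j$ explored edges and $\omega^2$ elsewhere gives a configuration with law $\PP_p$, and these configurations converge to $\omega$.

The clusters of $\omega$ satisfy $K(y)=K^1(y)$.
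Let $T$ be the event that $K(y)$ and $K(z)$ are equal or adjacent.
Sprinkling shows $\PP(T)\leq\eps\inv\tau_{p'}(y,z)$.
Outside $T$ the configurations $\omega$ and $\omega^2$ agree on all edges meeting $K(z)$, so $K(z)=K^2(z)$.
This proves \eqref{eq:meet}.
Sprinkling the paths from $w$ to $wa$ gives in the same way
\begin{align*}
\PP_p(K^1(y)a\cap K^2(z)\neq\emptyset)&\leq\PP(T)+\eps^{-|a|}\tau_{p'}(y,z),\\
\PP_p(\#(K^1(y)a\cap K^2(z))\geq n_a)&\leq\PP(T)+2\tau_{p'}(y,z).
\end{align*}
Now take $y=1$ and $z=x*a$.
Every $w\in x\G_a\cap K^1\cap K^2$ satisfies $wa=z\theta(w)\in K^1a\cap z\theta(K^2)$.
The set $z\theta(K^2)$ is independent of $K^1$ and has the law of $K^2(z)$.
This yields \eqref{eq:once} and \eqref{eq:often}.
\end{proof}

\section{The two-point function on a general Cayley graph}\label{sec:general}
In this section $\G$ and $S$ are arbitrary.

\subsection{Intersections of independent clusters}
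Fix an integer $k\geq1$ and a set $W$ of vertices.
For a tuple $y=(y_1,\ldots,y_k)$ of vertices let
\[
X_y\coloneqq W\cap K^1(y_1)\cap\dots\cap K^k(y_k),
\]
and write $X(z)$ if all $y_i$ are equal to $z$.
Then $\EE_p\#X(z)=\sum_{x\in W}\tau_p(z,x)^k$.
Our aim is the following statement.

\begin{proposition}\label{prop:sharp}
Let $p<p'$ and suppose that $\sup_{z\in\G}\PP_{p'}(\#X(z)\geq n)\to0$ as $n\to\infty$.
Then there is $C<\infty$ such that
\[
\sum_{x\in W}\tau_p(z,x)^k\leq C\,\PP_{p'}(X(z)\neq\emptyset)\qquad\text{for all }z\in\G.
\]
\end{proposition}

Declare each vertex of $W$ independently to be a \emph{ghost} with probability $h\in(0,1)$.
Let $Y_y$ be the set of ghosts in $X_y$ and put
\[
M_y(p,h)\coloneqq\PP_{p,h}(Y_y\neq\emptyset),\qquad M^*(p,h)\coloneqq\sup_yM_y(p,h).
\]
These definitions also make sense on a finite subgraph $G'$ of $G$.
The next lemma takes the place of the differential inequality of \cite{AB87}.

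\begin{lemma}\label{la:step}
On a finite subgraph $G'$ we have for all $y$, all $\delta\in(0,1)$, and all integers $L\geq1$
\[
M_y((1-\delta)p,h/2)\leq\Bigl(\tfrac12+ke^{-\delta L}+L^kM^*(p,h)\Bigr)M_y(p,h).
\]
\end{lemma}
\begin{proof}
Order the vertices, write $Y=Y_y$, and on $\{Y\neq\emptyset\}$ let $x=\min Y$.
For $x'\in Y\setminus\{x\}$ let $n_i(x')$ be the number of edges that are pivotal in $\omega^i$ for both $y_i\lr x$ and $y_i\lr x'$.
The $j$-th pivotal edge for $y_i\lr x$ is pivotal for $y_i\lr x'$ if and only if $x'\notin C_j$.
Since the sets $C_j$ increase, the common pivotal edges are the first $n_i(x')$ pivotal edges for $y_i\lr x$.

For $n\in\{0,\ldots,L-1\}^k$ let $E_n$ be the event that some $x'\in Y\setminus\{x\}$ has $n_i(x')=n_i$ for all $i$.
We claim that
\begin{equation}\label{eq:branch}
\PP_{p,h}(E_n)\leq M^*(p,h)M_y(p,h).
\end{equation}
On $E_n$ let $s_i$ be the $n_i$-th stem of $y_i\lr x$ in $\omega^i$.
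Fix a possible value $(x,s)$ of $x$ and $s=(s_1,\ldots,s_k)$, and condition on the event $[s]$ that $\omega^i\in[s_i]$ for all $i$.
The remaining variables are the ghosts and the edges of $G'-C(s_i)$ in the $i$-th copy.
In terms of these define
\begin{align*}
A&=\{x\text{ is a ghost and }u(s_i)\lr x\text{ in }G'-C(s_i)\text{ for all }i\},\\
B&=\{\text{some ghost }x'\text{ has }u(s_i)\lr x'\text{ in }G'-C(s_i)\text{ for all }i\},\\
Q&=\{Y\text{ contains no vertex smaller than }x\}.
\end{align*}
The events $A,B$ are increasing, $Q$ is decreasing, and $\PP(B)\leq M^*(p,h)$.

Suppose that $E_n$ occurs with the value $(x,s)$, and let $x'$ be as in its definition.
Then $x$ and $x'$ lie outside $C(s_i)$, so both are connected to $u(s_i)$ in $G'-C(s_i)$.
By Lemma~\ref{la:stem}(1) these two connections have no common pivotal edge.
Lemma~\ref{la:stem}(2) and $x\neq x'$ now show that $(A\circ B)\cap Q$ occurs.
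Therefore Lemma~\ref{la:bk} gives
\[
\PP_{p,h}(E_n)\leq M^*(p,h)\sum_{(x,s)}\PP_{p,h}([s]\cap A\cap Q).
\]
On $[s]\cap A\cap Q$ we have $x=\min Y$, and $s_i$ is the $n_i$-th stem of $y_i\lr x$ by Lemma~\ref{la:stem}(1).
So the events in the sum are disjoint subsets of $\{Y\neq\emptyset\}$.
This proves \eqref{eq:branch}.

Now close every open edge in every copy with probability $\delta$ and remove every ghost with probability $1/2$, all independently.
This produces the parameters $((1-\delta)p,h/2)$ and replaces $Y$ by a subset $Y'$.
If $\#Y=1$, then $Y'\neq\emptyset$ has conditional probability at most $1/2$.

Suppose that $\#Y\geq2$ and no $E_n$ occurs.
Let $I$ be the set of all $i$ for which $y_i\lr x$ has at least $L$ pivotal edges.
Every $x'\in Y\setminus\{x\}$ has $n_i(x')\geq L$ for some $i\in I$, and in particular $I\neq\emptyset$.
If for each $i\in I$ one of the first $L$ pivotal edges for $y_i\lr x$ gets closed, then $Y'=\emptyset$.
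So $Y'\neq\emptyset$ has conditional probability at most $k(1-\delta)^L\leq ke^{-\delta L}$.
The remaining case is covered by summing \eqref{eq:branch} over the $L^k$ values of $n$.
\end{proof}

\begin{lemma}\label{la:linear}
For $p<q$ there is $\eta=\eta(k,p,q)>0$ such that $M^*(q,h)\leq\eta$ implies
\[
\EE_p\#X_y\leq\frac3h\,M_y(q,h)\qquad\text{for all }y.
\]
\end{lemma}
\begin{proof}
The quantities $M_y$ and $M^*$ decrease when we pass to a subgraph.
By monotone convergence we may therefore work on a finite subgraph.
Put $\delta=(1-p/q)/2$ and
\[
\delta_j=\delta(j+1)^{-2},\qquad L_j=\kappa(j+1)^3,\qquad q_0=q,\qquad q_{j+1}=(1-\delta_j)q_j.
\]
Then $q_j\geq(1-2\delta)q=p$ for all $j$.
Choose first the integer $\kappa$ large and then $\eta$ small such that the numbers
\[
\gamma_j\coloneqq2ke^{-\delta\kappa(j+1)}+6\eta L_j^k2^{-j}
\]
satisfy $\sum_{j\geq0}\gamma_j\leq1$.
We claim that for all $y$ and $n\geq0$
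\[
M_y(q_n,2^{-n}h)\leq2^{-n}\prod_{j<n}(1+\gamma_j)\,M_y(q,h)\leq3\cdot2^{-n}M_y(q,h).
\]
This is clear for $n=0$.
If it holds for $n$, then $M^*(q_n,2^{-n}h)\leq3\eta2^{-n}$, and Lemma~\ref{la:step} with $\delta_n$ and $L_n$ gives it for $n+1$.
Finally, $M_y(p,h')/h'\to\EE_p\#X_y$ as $h'\to0$.
Taking $h'=2^{-n}h$ and using $p\leq q_n$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Choose $q\in(p,p')$ and let $\eps=(p'-q)/(1-q)$.
For a tuple $y$ put $m=M_y(q,h)$.
For $i\geq2$ the clusters $K^1(y_1)$ and $K^i(y_i)$ meet with $\PP_q$-probability at least $m$, so $\tau_{p'}(y_1,y_i)\geq\eps m$ by \eqref{eq:meet}.
If $Y_y\neq\emptyset$ and $y_1\lr y_i$ in $\omega^i$ for all $i$, then $X(y_1)$ contains a ghost.
Harris' inequality thus gives for every $n$
\[
\eps^{k-1}m^k\leq M_{(y_1,\ldots,y_1)}(p',h)\leq\sup_z\PP_{p'}(\#X(z)\geq n)+nh.
\]
Hence $M^*(q,h)\to0$ as $h\to0$.
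Fix $h$ with $M^*(q,h)\leq\eta(k,p,q)$.
Since $M_{(z,\ldots,z)}(q,h)\leq\PP_{p'}(X(z)\neq\emptyset)$, Lemma~\ref{la:linear} gives the claim with $C=3/h$.
\end{proof}

\subsection{Centralizers and conjugacy classes}
We first apply Proposition~\ref{prop:sharp} to two clusters and a subgroup.

\begin{proposition}\label{prop:centralizer}
Let $p<q<p'$ and suppose that $\tau_{p'}$ vanishes at infinity on $\G$.
Let $H\leq\G$ be a subgroup with infinite centralizer.
Then there is $C<\infty$ such that
\[
\sum_{h\in H}\tau_p(xh)^2\leq C\,\PP_q(xH\cap K^1\cap K^2\neq\emptyset)\qquad\text{for all }x\in\G.
\]
In particular, $\tau_p\in\ell^2(H)$.
\end{proposition}
\begin{proof}
Let $c>0$.
The set $B=\{\tau_{p'}\geq c\}$ is finite, so we can choose a finite set $A\subseteq Z(H)$ with $\#A>\#B$.
For every $x\in\G$ there is $a\in A$ with $xax\inv\notin B$.
Since $H\subseteq Z(a)$, inequality \eqref{eq:often} for $\theta=\mathrm{id}$ and the parameters $q<p'$ gives
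\[
\sup_{x\in\G}\PP_q\Bigl(\#(xH\cap K^1\cap K^2)\geq\max_{a\in A}n_a\Bigr)\leq3c/\eps .
\]
Here $c$ is arbitrary and $\eps$ does not depend on it.
For $W=H$ and $k=2$ the set $xX(x\inv)$ has the law of $xH\cap K^1\cap K^2$.
So Proposition~\ref{prop:sharp} applies to the parameters $p<q$.
\end{proof}

The next two statements carry information from a union of twisted conjugacy classes to the whole group.

\begin{lemma}\label{la:vanish}
Let $D\subseteq\G$ be infinite with $\G*D=D$ and let $p<p'$.
If $\tau_{p'}$ vanishes at infinity on $D$, then $\tau_p$ vanishes at infinity on $\G$.
\end{lemma}
\begin{proof}
Suppose that $\tau_p\geq c>0$ on an infinite set $E$ and let $a\in D$.
By \eqref{eq:harris} we have $\tau_{p'}(x*a)\geq c^2\tau_p(a)>0$ for $x\in E$.
So $x*a$ takes only finitely many values on $E$, and there is $x_0\in E$ such that $x_0\inv E\cap\G_a$ is infinite.
Every $h$ in this set satisfies $\tau_p(h)\geq c^2$ and $a\inv ha=\theta(h)$.
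Lemma~\ref{la:order} gives $\tau_{p'}(a)\geq c^4$.
As $a\in D$ was arbitrary, this is a contradiction.
\end{proof}

\begin{proposition}\label{prop:doubling}
Let $D\subseteq\G$ be infinite with $\G*D=D$, let $k\geq1$ be an integer, and let $p<p'$.
If $\tau_{p'}\in\ell^k(D)$, then $\tau_p\in\ell^{2k}(\G)$.
\end{proposition}
\begin{proof}
Take $q\in(p,p')$ and $2k$ independent copies of percolation with parameter $q$.
The sets $X(z)=K^1(z)\cap\dots\cap K^{2k}(z)$ form a random partition of $\G$ with $\G$-invariant law.
By Proposition~\ref{prop:sharp} with $W=\G$ it suffices to show that $X(1)$ is almost surely finite.

Let $a\in D$.
We group the copies into $k$ independent pairs and use \eqref{eq:once}:
\[
\sum_{x\G_a\in\G/\G_a}\PP_q(X(1)\cap x\G_a\neq\emptyset)\leq(\eps\inv+\eps^{-|a|})^k\sum_{b\in\G*a}\tau_{p'}(b)^k<\infty .
\]
So almost surely every class $X(z)$ meets only finitely many left cosets of $\G_a$.
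Let $X^0(z)$ be the union of those sets $X(z)\cap x\G_a$ that are finite.
This is a finite set.
If it is non-empty, let $z$ distribute a unit mass equally over it.
By the mass transport principle the expected mass received by $1$ is at most $1$.
On the event that $X(1)$ is infinite and $X(1)\cap\G_a$ is finite, the vertex $1$ receives infinite mass.
This event is therefore a null set, and \eqref{eq:often} gives
\[
\PP_q(\#X(1)=\infty)\leq\PP_q(\#(\G_a\cap K^1\cap K^2)=\infty)\leq3\eps\inv\tau_{p'}(a).
\]
The infimum of the right hand side over $a\in D$ is zero.
\end{proof}

\subsection{Exponential decay}
It remains to improve decay to exponential decay.
Put $\sigma_p(R)\coloneqq\sup\{\tau_p(x)\mid |x|\geq R\}$.

\begin{proposition}\label{prop:exp}
Let $p<p'$.
If $\tau_{p'}$ vanishes at infinity on $\G$, then there is $c>0$ with $\tau_p(x)\leq e^{-c|x|}$ for all $x\in\G$.
\end{proposition}

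We fix $x\neq1$ and work on a finite connected subgraph $G'$ containing $1$ and $x$.
Distances are still measured in $G$.
On $\{1\lr x\}$ let $e_1,\ldots,e_N$ be the pivotal edges, where $e_i$ leads from $v_{i-1}$ to $u_i$, and put $u_0=1$ and $v_N=x$.
We call $(u_i,v_i)$, $0\leq i\leq N$, a \emph{bead} of length $d(u_i,v_i)$.
Its \emph{adjacent edges} are those of $e_i,e_{i+1}$ that exist.

By Russo's formula the logarithmic derivative of $t\mapsto\PP_t(1\lr x)$ is at least $\EE_t[N\mid1\lr x]$.
Integrating and exhausting $G$ we obtain for $m>0$
\begin{equation}\label{eq:russo}
\PP_t(N\geq m\mid1\lr x)\geq\tfrac12\ \text{ for all }G'\text{ and }t\leq q
\quad\Longrightarrow\quad
\tau_{q-\delta}(x)\leq e^{-\delta m/2}.
\end{equation}

\begin{lemma}\label{la:bead}
For a set $F$ of edges, an integer $m\geq1$, and $R\geq1$ let $E(F,m,R)$ be the event that $1\lr x$, fewer than $m$ pivotal edges lie in $F$, and some bead of length at least $R$ has its adjacent edges in $F$.
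Then
\[
\PP_t(E(F,m,R)\mid1\lr x)\leq m^2\sigma_t(R).
\]
\end{lemma}
\begin{proof}
Let $(u_i,v_i)$ be such a bead, $s$ the $i$-th stem of $1\lr x$, and $s'$ the $(N-i)$-th stem of $x\lr1$.
The sets $C(s)$ and $C(s')$ are disjoint, and the tips $u_i$ and $v_i$ lie in $G''=G'-C(s)-C(s')$.
By Lemma~\ref{la:stem} the tips are joined by two edge-disjoint open paths in $G''$.
By Lemma~\ref{la:bk} with trivial $Q$, a given pair $(s,s')$ therefore arises with probability at most
\[
\sigma_t(R)\,\PP_t\bigl([s]\cap[s']\cap\{u(s)\lr u(s')\text{ in }G''\}\bigr).
\]
Let $j,j'\in\{0,\ldots,m-1\}$ be the numbers of pivotal edges of $s$ and $s'$ that lie in $F$.
On the displayed event we have $1\lr x$.
Moreover, by Lemma~\ref{la:stem}(1), $s$ is the stem of $1\lr x$ that ends with the $j$-th pivotal edge in $F$, or the $0$-th stem if $j=0$.
In the same way $j'$ determines $s'$.
So for fixed $(j,j')$ the displayed events are disjoint subsets of $\{1\lr x\}$, and the lemma follows by summation.
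\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
We first show that the decay is faster than polynomial.
If $|x|\geq2mR$ and $N<m$, then some bead has length at least $R$.
Hence Lemma~\ref{la:bead}, with $F$ the set of all edges, and \eqref{eq:russo} give
\begin{equation}\label{eq:scale}
m^2\sigma_q(R)\leq\tfrac12\quad\Longrightarrow\quad\sigma_{q-\delta}(2mR)\leq e^{-\delta m/2}
\end{equation}
for all $0<\delta<q$.
Now fix $\delta=(p'-p)/2$ and $q=p'-\delta$.
Choose an integer $\kappa$ with $\kappa^216^{j+1}\exp(-\delta\kappa2^{j-2})\leq1/2$ for all $j\geq0$, and then $R_0\geq1$ with $\kappa^2\sigma_{p'}(R_0)\leq1/2$.
Put
\[
m_j=\kappa4^j,\qquad q_j=q+2^{-j}\delta,\qquad R_{j+1}=2m_jR_j.
\]
By induction, \eqref{eq:scale} yields $m_j^2\sigma_{q_j}(R_j)\leq1/2$ and $\sigma_{q_{j+1}}(R_{j+1})\leq\exp(-\delta\kappa2^{j-2})$ for all $j$.
Since $\log R_j=O(j^2)$, it follows that $\sigma_q(r)=O(r^{-4})$.
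So we can fix an integer $R\geq1$ with
\[
\sum_{r>R}r^2\sigma_q(r)\leq\tfrac14 .
\]

Next we show that the number of pivotal edges is linear in $n=|x|$ if $n>R$.
The \emph{height} of an edge $\{v,w\}$ is $\min(|v|,|w|)$.
Let $F(l,r)$ be the set of edges with height in $[l-r,l+r]$.
On $\{1\lr x\}$ call $l\in\{0,\ldots,n-1\}$ \emph{sparse} if for every integer $r\geq1$ fewer than $r/R$ pivotal edges lie in $F(l,r)$.

Let $l$ be sparse.
Then $F(l,R)$ contains no pivotal edge.
Along $u_0,v_0,u_1,\ldots,v_N$ the word length goes from $0$ to $n$, and no pivotal edge has height $l$.
So there is a bead with $|u_i|\leq l<|v_i|$.
If $r$ is its length, then its adjacent edges lie in $F(l,r)$.
If there is an adjacent edge, this forces $r>R$, and otherwise $r=n>R$.
Thus $E(F(l,r),r,r)$ occurs for some $r>R$, and Lemma~\ref{la:bead} gives
\begin{equation}\label{eq:sparse}
\PP_t(l\text{ is sparse}\mid1\lr x)\leq\tfrac14\qquad\text{for }t\leq q.
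\end{equation}

On the other hand, every non-sparse $l$ is the center of an interval $[l-r,l+r]$ that contains the heights of at least $r/R$ pivotal edges.
By the Vitali covering lemma there are disjoint intervals among these whose triples cover all non-sparse $l$.
Each triple contains $6r+1\leq7r$ integers, so at most $7RN$ values of $l$ are non-sparse.
If $N<n/(14R)$, then at least $n/2$ values are sparse.
By \eqref{eq:sparse} and Markov's inequality this has conditional probability at most $1/2$.
Now \eqref{eq:russo} gives $\tau_p(x)\leq\exp(-\delta|x|/(28R))$ for $|x|>R$.
For the remaining $x\neq1$ we use $\tau_p(x)\leq1-(1-p)^{\#S}<1$.
\end{proof}

\section{The non-uniqueness phase for products and matrix groups}\label{sec:main}
\subsection{Products}
All we need from the product $\G_1\times\G_2$ is that $\G_1$ is an infinite normal subgroup with infinite centralizer.

\begin{theorem}\label{thm:product}
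Let $\G$ be a finitely generated group with an infinite normal subgroup $\G_1$ such that $Z(\G_1)$ is infinite.
On every Cayley graph of $\G$ and for every $p<p_u$ we have
\[
\tau_p\in\ell^2(\G_1),\qquad\tau_p\in\ell^4(\G),
\]
and there is $c>0$ with $\tau_p(x)\leq e^{-c|x|}$ for all $x\in\G$.
In particular, $p_{\exp}=p_u$.
\end{theorem}
\begin{proof}
We take $\theta=\mathrm{id}$ and let $p<p'<p_u$.
Suppose that $\tau_p(h)\geq c>0$ for infinitely many $h\in\G_1$.
By Lemma~\ref{la:order} we get $\tau_{p'}\geq c^2$ on $Z(\G_1)$.
Since $Z(\G_1)$ is infinite and normal, this contradicts the second part of that lemma.
So $\tau_p$ vanishes at infinity on $\G_1$ for all $p<p_u$.

Each of the following conclusions now holds for all $p<p_u$, since we may use the preceding ones at a slightly larger parameter.
By Lemma~\ref{la:vanish} with $D=\G_1$ the function $\tau_p$ vanishes at infinity on $\G$.
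By Proposition~\ref{prop:exp} it decays exponentially.
By Proposition~\ref{prop:centralizer} it lies in $\ell^2(\G_1)$.
By Proposition~\ref{prop:doubling} with $D=\G_1$ and $k=2$ it lies in $\ell^4(\G)$.
\end{proof}

\subsection{Symplectic and special linear groups}
Let $n\geq4$ be even and let $J$ be the block diagonal $n\times n$ matrix with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
We treat two cases at once.
\begin{enumerate}
\item[(Sp)] $\G=\Sp_n(\Z)=\{x\in\SL_n(\Z)\mid x^TJx=J\}$ and $S$ is arbitrary.
We put $\theta=\mathrm{id}$ and $D=\{\beta\in\G\mid\beta^2=1\}$.
\item[(SL)] $\G=\SL_n(\Z)$ and $S$ is closed under transposition.
We put $\theta(x)=(x^T)\inv$ and $D=\{\beta\in\G\mid\beta^T=-\beta\}$.
\end{enumerate}
In both cases $\theta(S)=S$ and $\G*D=D$.
A \emph{transvection} is a matrix $t=1+vf^T$ with $v,f\in\Z^n\setminus\{0\}$ and $f^Tv=0$, where in case (Sp) we require $f\in\Z Jv$.
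Transvections are elements of $\G$ of infinite order, and their conjugates are transvections.
Two transvections $1+vf^T$ and $1+v'f'^T$ commute if
\begin{equation}\label{eq:commute}
f^Tv'=f'^Tv=0.
\end{equation}
Part (3) of the next lemma replaces the product structure.
Relations of this kind are well known from the theory of identities with constants in linear groups (see \cite{Tom85}).

\begin{lemma}\label{la:transvection}
\begin{enumerate}
\item Any two transvections commute with a common third one.
\item Some finite set $T_0$ of transvections has finite centralizer.
\item The set $D$ is infinite, and $\beta\theta(t)\beta\inv\in Z(t)$ for every $\beta\in D$ and every transvection $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Given $(v,f)$ and $(v',f')$ choose an integer vector $v''\neq0$ with $f^Tv''=f'^Tv''=0$.
In case (Sp) put $f''=Jv''$.
In case (SL) choose an integer vector $f''\neq0$ orthogonal to $v,v',v''$, which is possible as $n\geq4$.
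Then \eqref{eq:commute} applies.

(2) Let $b_1,\ldots,b_n$ be the standard basis.
In case (Sp) an element of $\G$ commuting with $1+b_i(Jb_i)^T$ maps $b_i$ to $\pm b_i$.
In case (SL) an element commuting with all $1+b_ib_j^T$, $i\neq j$, is scalar.

(3) Write $t=1+vf^T$ and $\beta\theta(t)\beta\inv=1+v'f'^T$.
In case (Sp) we have $f=mJv$ and can take $v'=\beta v$ and $f'=mJ\beta v$.
The matrix $J\beta$ is skew-symmetric because $\beta^TJ=J\beta\inv=J\beta$.
So $v^TJ\beta v=0$, which is \eqref{eq:commute}.
In case (SL) we have $\theta(t)=1-fv^T$ and can take $v'=\beta f$ and $f'^T=-v^T\beta\inv$.
Then \eqref{eq:commute} holds because $\beta$ and $\beta\inv$ are skew-symmetric.

It remains to see that $D$ is infinite.
In case (Sp) let $\beta=\operatorname{diag}(-1,-1,1,\ldots,1)$ and $v=b_1+b_3$.
As $\beta v\neq\pm v$, the conjugates of $\beta$ by the powers of $1+v(Jv)^T$ are distinct.
In case (SL) the matrix $(1+mb_1b_3^T)*J\in D$ has the entry $m$ at position $(1,4)$.
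\end{proof}

\begin{theorem}\label{thm:arithmetic}
In the cases \textup{(Sp)} and \textup{(SL)} and for every $p<p_u$ we have $\tau_p\in\ell^8(\G)$, and there is $c>0$ with $\tau_p(x)\leq e^{-c|x|}$ for all $x\in\G$.
In particular, $p_{\exp}=p_u$.
\end{theorem}
\begin{proof}
Let $p<p_1<p_2<p_3<p_4<p_u$ and let $t$ be a transvection.
We first show that $\tau_p$ vanishes at infinity on $Z(t)$.
Suppose that $\tau_p(h)\geq c>0$ for infinitely many $h\in Z(t)$.
Let $t'$ be any transvection and let $t''$ be a transvection commuting with $t$ and $t'$.
Three applications of Lemma~\ref{la:order} give, for all $j\in\Z$,
\[
\tau_{p_1}(t^j)\geq c^2,\qquad\tau_{p_2}((t'')^j)\geq c^4,\qquad\tau_{p_3}(t')\geq c^8 .
\]
So $\tau_{p_3}$ is bounded below on the set of all transvections.
This contradicts the second part of Lemma~\ref{la:order}.

Now consider the elements $\beta\in D$ with $\tau_p(\beta)\geq c$ for some $c>0$.
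They satisfy $\tau_p(\beta\theta(t)\beta\inv)\geq c^2\tau_p(t)$.
By Lemma~\ref{la:transvection}(3) and the previous paragraph, $\beta\theta(t)\beta\inv$ takes only finitely many values for each $t\in T_0$.
As $Z(\theta(T_0))$ is finite, there are only finitely many such $\beta$.
Thus $\tau_p$ vanishes at infinity on $D$ for all $p<p_u$.
By Lemma~\ref{la:vanish} and Proposition~\ref{prop:exp} it decays exponentially on $\G$ for all $p<p_u$.

Finally, fix a transvection $t$ and put $a=\theta(t)$ and $H=Z(a)$.
The subgroups $H$ and $Z(t)$ have infinite centralizers, since these contain $a$ and $t$, respectively.
Proposition~\ref{prop:centralizer} and inequality \eqref{eq:once} for ordinary conjugation give a constant $C$ with
\[
\sum_{h\in H}\tau_p(xh)^2\leq C\tau_{p_2}(xax\inv)\qquad\text{for all }x\in\G.
\]
The map $xH\mapsto xax\inv$ is injective, and it sends the cosets meeting $D$ into $Z(t)$.
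Therefore
\[
\sum_{\beta\in D}\tau_p(\beta)^4\leq\sum_{xH\cap D\neq\emptyset}\Bigl(\sum_{h\in H}\tau_p(xh)^2\Bigr)^2\leq C^2\sum_{b\in Z(t)}\tau_{p_2}(b)^2 ,
\]
which is finite by Proposition~\ref{prop:centralizer}.
So $\tau_p\in\ell^4(D)$ for all $p<p_u$, and Proposition~\ref{prop:doubling} with $k=4$ gives $\tau_p\in\ell^8(\G)$.
\end{proof}

\subsection{Growth rate and optimality}\label{sec:growth}
Let $\gr\coloneqq\lim_{r\to\infty}(\#\{x\in\G\mid|x|\leq r\})^{1/r}$.

\begin{corollary}\label{cor:growth}
In the situation of Theorem~\ref{thm:product} we have $p_u\leq\gr^{-1/4}$.
In the situation of Theorem~\ref{thm:arithmetic} we have $p_u\leq\gr^{-1/8}$.
\end{corollary}
\begin{proof}
Since $\tau_p(x)\geq p^{|x|}$, the convergence of $\sum_x\tau_p(x)^s$ implies $p^s\gr\leq1$.
\end{proof}

We now show that the first bound is attained up to a constant factor for arbitrarily large growth rates.
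Let $F_2$ be free on $a,b$ and put $a_r=b^rab^{-r}$.
The elements $a_r$, $r\in\Z$, freely generate a normal subgroup $F_\infty$, and every element of $F_2$ is uniquely of the form $fb^j$ with $f\in F_\infty$ and $j\in\Z$.
For $m\geq1$ let $S_m\subseteq F_2\times F_2$ consist of the eight \emph{short} generators
\[
(a^{\pm1},1),\quad(b^{\pm1},1),\quad(1,a^{\pm1}),\quad(1,b^{\pm1})
\]
and the $2m$ \emph{long} generators $(a_r,a_r)^{\pm1}$ with $r\in\{2,4,\ldots,2^m\}$.

\begin{lemma}\label{la:count}
In the Cayley graph of $(F_2\times F_2,S_m)$ there are at most $(40m^{1/4})^L$ self-avoiding paths of length $L$ from $(1,1)$ to $(b^j,1)$, for every $j\in\Z$.
\end{lemma}
\begin{proof}
The \emph{type} of a path records for each step the short generator that is used or, for a long step, only its sign.
There are at most $10^L$ types.
Give a long step $(a_r,a_r)^{\pm1}$ at time $t$ the label $r_t=r$, and a short step $(a^{\pm1},1)$ or $(1,a^{\pm1})$ the label $r_t=0$.
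The type and the labels determine the path.

Write the $i$-th coordinate of the path before step $t$ as $f_i(t)b^{j_i(t)}$.
The exponents $j_i(t)$ depend only on the type.
A labelled step that moves the $i$-th coordinate leaves $j_i$ unchanged and multiplies $f_i$ on the right by the letter $a_{r_t+j_i(t)}^{\pm1}$.
For $i=1,2$ the resulting word is trivial in $F_\infty$.
So its letters admit a non-crossing perfect matching in which matched letters are mutually inverse.
There are at most $2^L$ non-crossing matchings for each $i$.
We fix the type and the two matchings, which leaves at most $40^L$ cases, and show that at most $m^{L/4}$ labellings are possible.

If the steps $s$ and $t$ are matched in the $i$-th coordinate, then
\begin{equation}\label{eq:match}
r_s-r_t=j_i(t)-j_i(s).
\end{equation}
The two matchings form a multigraph on the labelled steps in which long steps have degree two and short steps have degree one.
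Its components are paths and even cycles.
By \eqref{eq:match} one label determines all labels in its component.
A path component ends in a short step, so its labels are determined.
A cycle of length at least four has at most $m$ labellings, and there are at most $L/4$ such cycles.

It remains to consider two long steps $s<t$ that are matched in both coordinates.
As the matchings are non-crossing, $f_i(t+1)=f_i(s)$ for $i=1,2$.
If $r_s=r_t$, then \eqref{eq:match} also gives $j_i(t+1)=j_i(s)$ for $i=1,2$, which is impossible for a self-avoiding path.
So \eqref{eq:match} prescribes a non-zero value of $r_s-r_t$.
A non-zero integer is a difference of two powers of $2$ in at most one way.
Hence $r_s$ and $r_t$ are determined.
\end{proof}

\begin{theorem}\label{thm:optimal}
The Cayley graph of $(F_2\times F_2,S_m)$ satisfies
\[
\tfrac1{40}\gr^{-1/4}\leq\tfrac1{40}m^{-1/4}\leq p_u\leq(2m-1)^{-1/4}\qquad\text{and}\qquad p_{2\to2}\leq(2m-1)^{-1/2}.
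\]
For every $s\in(0,4)$ and all sufficiently large $m$ there is $p<p_u$ with $\sum_x\tau_p(x)^s=\infty$.
Moreover, $p_{2\to2}<p_{\exp}=p_u$ for all sufficiently large $m$.
\end{theorem}
\begin{proof}
Let $40m^{1/4}p<1$.
A path from $(1,1)$ to $(b^j,1)$ has length at least $j$, so Lemma~\ref{la:count} gives
\[
\tau_p((b^j,1))\leq\sum_{L\geq j}(40m^{1/4}p)^L\longrightarrow0\qquad\text{as }j\to\infty.
\]
By \eqref{eq:pu} this proves $p_u\geq\frac1{40}m^{-1/4}$.
The long generators and their inverses come from a basis of a free group of rank $m$, so $\gr\geq2m-1\geq m$.
Together with Corollary~\ref{cor:growth} this gives the remaining bounds on $p_u$.

As in the proof of that corollary, $\sum_x\tau_p(x)^s=\infty$ for $p>(2m-1)^{-1/s}$.
If $s<4$, then $(2m-1)^{-1/s}<\frac1{40}m^{-1/4}$ for large $m$.
Finally, a matrix that is bounded on $\ell^2(\G)$ has square summable columns, so the case $s=2$ gives the bound on $p_{2\to2}$.
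The equality $p_{\exp}=p_u$ is part of Theorem~\ref{thm:product}.
\end{proof}

\end{document}
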